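\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\title{Optimal dimensions for $C^r$ isometric embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\boldsymbol{R}}
\newcommand{\Z}{\boldsymbol{Z}}
\newcommand{\T}{\boldsymbol{T}}
\newcommand{\inner}[2]{\left\langle{#1},{#2}\right\rangle}
\newcommand{\ep}{\varepsilon}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Met}{\operatorname{Met}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
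\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\begin{abstract}
We study the least dimension in Nash's embedding theorem
for metrics and maps of class $C^r$, where $3\le r<\infty$.
We prove that every $C^r$ isometric immersion of a generic
$C^r$ metric is \emph{free} at every point.
The proof rests on the intrinsicity of the product of
the jump of a map along an edge and the normal curvature of the edge.
It follows that the least dimension for local $C^r$ isometric embeddings
of $n$-manifolds is exactly $n(n+3)/2$, rather than
the Janet dimension $n(n+1)/2$.
For closed manifolds of dimension $n=8,12,16,\dots$,
we show that the least dimension is exactly $n(n+5)/2$.
\end{abstract}
\maketitle

\section{Introduction}
The subject of this paper is the number of Euclidean dimensions needed
to realize a Riemannian metric without loss of differentiability.
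Throughout, $n\ge2$ and $r\ge3$ are integers, manifolds are smooth,
and $s_n:=n(n+1)/2$.
A map $f$ from a Riemannian $n$-manifold $(M,g)$ to $\R^N$
is {\it isometric\/} if its first fundamental form
$I(f):=\inner{df}{df}$ equals $g$.
A $C^2$ map is {\it free\/} if its $n+s_n$ partial derivatives
$f_i$, $f_{ij}$ $(i\le j)$ are linearly independent at each point.

Nash \cite{Nash} proved that each $C^r$ metric on a closed $n$-manifold
is induced by a $C^r$ embedding into $\R^N$ with $N=n(3n+11)/2$.
We denote by $N_r(n)$ the least $N$ for which this statement is true,
and by $N_r^{\loc}(n)$ the least $N$ for which it is true
for germs of metrics.
Finding the least dimension is one of the basic problems left open by
Nash's theorem; see \cite{GR,PDR,Gromov}.

For analytic germs, the answer is $s_n$,
as conjectured by Schl\"afli
and proved by Janet \cite{Janet} and Cartan \cite{Cartan}.
Smooth germs can be realized in dimension $s_n+n$ \cite{Greene,GR},
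and generic ones cannot be realized smoothly below $s_n$ \cite{GR}.
For closed manifolds, Gromov \cite[3.1.7]{PDR} lowered Nash's bound to
$s_n+2n+3$ for $r\ge5$, and G\"unther \cite{G2,G3} lowered it to
$\max\{s_n+2n,\,s_n+n+5\}$ for smooth metrics.
These bounds for non-analytic metrics come from free maps,
which do not exist below dimension $s_n+n$.
In the smooth category, however, freeness is not necessary.
Smooth surfaces are locally realized in $\R^4$ \cite{Poznyak},
and according to the recent preprints \cite{O3,O4},
closed ones have smooth isometric immersions into $\R^4$,
whereas $\R^3$ does not suffice even locally.
See also \cite{Long} for dimension four.
Apart from special obstructions for surfaces,
we know of no earlier lower bound for $N_r(n)$ or $N_r^{\loc}(n)$
which exceeds $s_n$.

Our approach comes from the geometry of singular surfaces.
Honda and Saji \cite{HS}, following the case of cuspidal edges
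in \cite{MSUY}, showed that the metric of a $5/2$-cuspidal edge
determines the product of its secondary cuspidal curvature
and its limiting normal curvature.
Thus an edge which is visible in the metric forces a normal curvature
of the realization to be non-zero.
We use this principle in arbitrary dimension and codimension,
for many edges at once.
We put into the metric edges whose jumps cancel each other,
and show that the corresponding jumps of a realization can cancel
only if it is free.
The conclusion is that {\it for a generic $C^r$ metric,
all $C^r$ isometric immersions are free\/} (Theorem \ref{thm:free}).
This leads to
\begin{equation}\label{eq:main}
 N_r^{\loc}(n)=\frac{n(n+3)}2\quad(n\ge2),\qquad
 N_r(n)=\frac{n(n+5)}2\quad(n=8,12,16,\dots).
\end{equation}
For example, no open piece of a surface with a generic $C^r$ metric
has a $C^r$ isometric immersion into $\R^4$.
For the remaining $n$, we obtain bounds for $N_r(n)$
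but not its value, see Table \ref{table}.
The lower bounds concern maps of class $C^r$ or $C^{r-1,1}$;
we assert nothing about less regular realizations.

The linear prototype of our obstruction is Ornstein's
$L^1$ non-inequality \cite{Ornstein}, and the nesting of edges
is modeled on its proofs by laminates \cite{CFM,KK}.
The local upper bound in \eqref{eq:main} is essentially known
\cite{Nash,Greene,GR}.
The global upper bound is G\"unther's number, which we extend to
$C^r$ metrics using his construction for smooth ones.

The sections are arranged in the following way.
In Section \ref{sec:edges}, we derive the product formula for edges
and study cycles of edges.
In Section \ref{sec:laminate}, we imitate a finite sequence of edges
by a smooth perturbation.
In Section \ref{sec:intrinsic}, we prove that generic metrics
force freeness, and obtain the lower bounds.
In Section \ref{sec:realization}, we construct isometric realizations
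in the matching dimensions.
One analytic lemma is proved in Appendix \ref{sec:app}.

\section{Edges}\label{sec:edges}
This section contains the algebraic part of the argument.

\subsection{The Gauss equation}
We denote by $B_R\subset\R^n$ the open ball of radius $R$ about $0$,
and by $\Sym$ the space of symmetric bilinear forms on $\R^n$.
Tensors are measured by the Euclidean norm.
We set $\|u\|_k:=\max_{j\le k}\|D^ju\|_{L^\infty}$,
which makes sense for $u\in C^{k-1,1}$.

If $f\in C^{2,1}$, $g\in C^2$ and $I(f)=g$, then
\begin{align}
 \label{eq:chr}
 2\inner{f_{ij}}{f_k}
 &=\partial_ig_{jk}+\partial_jg_{ik}-\partial_kg_{ij},\\
 \label{eq:gauss}
 2\inner{f_{ik}}{f_{jl}}-2\inner{f_{il}}{f_{jk}}
 &=\partial_j\partial_kg_{il}+\partial_i\partial_lg_{jk}
  -\partial_j\partial_lg_{ik}-\partial_i\partial_kg_{jl}.
\end{align}
Indeed, \eqref{eq:gauss} follows almost everywhere by differentiating
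\eqref{eq:chr}, and both of its sides are continuous.
For a vector $b$ normal to $f$ at a point, we set
$$
 \Pi(b):=2\inner{b}{D^2f}\in\Sym,
$$
which is twice the second fundamental form in the direction $b$.
An immersion is free at the point if and only if $\Pi$ is surjective.

\subsection{The product formula}
By a {\it second order system\/} for a vector-valued map $F$,
we mean an equation $\cE(F,DF,D^2F)=0$,
where $\cE$ is a vector-valued polynomial.
We write $\cE'(P)$ for the derivative of $\cE$
in its last argument at a $2$-jet $P$.

\begin{definition}
An {\it edge\/} is a pair $(\xi,z)$, where $\xi\in\R^n\setminus\{0\}$
and $z$ is a vector in the target of $F$.
It is {\it compatible\/} with $P$ if
$\cE'(P)(\xi^{\otimes2}\otimes z)=0$.
\end{definition}

To explain the name, suppose that a $C^{r-1}$ solution is smooth
up to a hypersurface with normal $\xi$ from both sides.
Then $D^rF$ jumps by a tensor $\xi^{\otimes r}\otimes z$,
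and differentiating the system $r-2$ times shows that
$(\xi,z)$ is compatible with the $2$-jet of $F$.

\begin{lemma}[Product formula]\label{lem:product}
Regard \eqref{eq:chr} and \eqref{eq:gauss} as a second order system
for $F=(g,f)$.
If an edge $(\xi,(A,b))$, with $A\in\Sym$ and $b\in\R^N$,
is compatible with a $2$-jet of $(g,f)$, then $b$ is normal to $f$, and
$$
 A+\Pi(b)=0\quad\text{on the hyperplane }\xi^\perp .
$$
\end{lemma}

\begin{proof}
The equation \eqref{eq:chr} gives $\xi_i\xi_j\inner{b}{f_k}=0$,
so $b$ is normal.
With $S:=A+\Pi(b)$, the equation \eqref{eq:gauss} gives
$$
 \xi_i\xi_kS_{jl}+\xi_j\xi_lS_{ik}-\xi_i\xi_lS_{jk}-\xi_j\xi_kS_{il}=0.
$$
Multiplying by $\xi_i\xi_kX_jY_l$ for $X,Y\in\xi^\perp$ and summing,
we obtain $S(X,Y)=0$.
\end{proof}

\begin{remark}
For a surface in $\R^3$, the lemma says that the metric determines
the jump $b$ multiplied by the normal curvature along the edge.
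This is the counterpart, for integer orders, of the identity
$K_\eta=\kappa_\nu r_c/24$ of Honda and Saji \cite[Lemma 4.3]{HS}.
There, the first non-smooth term of a sheet is a multiple of
$r_c\,y^{5/2}$, where $y$ is the distance from the edge,
and it contributes a multiple of $\kappa_\nu r_c\,y^{1/2}$
to the Gaussian curvature.
\end{remark}

\subsection{Cycles of edges}
For $j=0,\dots,r+1$, we set
$$
 \omega_j:=(1,j,0,\dots,0)\in\R^n,\qquad c_j:=(-1)^j\binom{r+1}{j}.
$$
The $(r+1)$-st difference of a polynomial of degree at most $r$
vanishes, and so
\begin{equation}\label{eq:cycle}
 \sum_{j=0}^{r+1}c_j\,\omega_j^{\otimes r}=0.
\end{equation}
Thus the jumps of the edges $(\omega_j,c_jA)$ add up to zero.
If the jumps of a realization nearly do the same,
then $A$ is near the image of $\Pi$:

\begin{lemma}\label{lem:cycle}
There exists $C_0=C_0(n,r)$ with the following property.
Let $\Pi$ be a linear map from a Euclidean space $H$ to $\Sym$.
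If $A\in\Sym$ and $\beta_0,\dots,\beta_{r+1}\in H$ satisfy
$c_jA+\Pi(\beta_j)=0$ on $\omega_j^\perp$ for each $j$, then
$$
 |A+\Pi(\beta_0)|\le
 C_0\,\|\Pi\|\,\Big|\sum_{j=0}^{r+1}\omega_j^{\otimes r}\otimes\beta_j\Big|.
$$
\end{lemma}

\begin{proof}
Let $\Theta$ be the sum on the right-hand side.
By \eqref{eq:cycle} and $c_0=1$, we have
$\Theta=\sum_{j\ge1}\omega_j^{\otimes r}\otimes(\beta_j-c_j\beta_0)$.
The tensors $\omega_1^{\otimes r},\dots,\omega_{r+1}^{\otimes r}$
are linearly independent by Vandermonde's determinant.
Hence $|\beta_j-c_j\beta_0|\le C|\Theta|$.
The form $S:=A+\Pi(\beta_0)$ satisfies
$c_jS=\Pi(c_j\beta_0-\beta_j)$ on $\omega_j^\perp$,
so its restriction to each $\omega_j^\perp$ has norm
at most $C\|\Pi\||\Theta|$.
A quadratic form which vanishes on three distinct hyperplanes is zero.
Therefore the largest norm of these restrictions is a norm on $\Sym$,
and the assertion follows.
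\end{proof}

\section{Laminated edges}\label{sec:laminate}
A $C^r$ metric has no actual edges.
In this section, we replace them by nested oscillations,
and replace one-sided limits by averages.
We fix edges $(\xi_1,a_1),\dots,(\xi_q,a_q)$ with $a_k\in\R^p$, and set
$$
 J_k:=\xi_k^{\otimes r}\otimes a_k,\qquad
 \Lambda:=\max_k|J_1+\dots+J_k|.
$$

\subsection{Construction of the perturbation}
The point of the next lemma is that the size of $w$
is controlled by $\Lambda$, regardless of $q$.

\begin{lemma}\label{lem:laminate}
For each $\delta\in(0,1)$, there exists $w\in C_c^\infty(B_3,\R^p)$ with
$\|w\|_{r-1}\le\delta$ and $\|w\|_r\le3\Lambda+\delta$
having the following property.
For each $x_*\in\overline B_1$, there exist smooth functions
$\mu_0,\dots,\mu_q\ge0$, supported in the $\delta$-ball about $x_*$,
such that
\begin{enumerate}
\item $\big|\int\mu_k-1\big|\le\delta$,
\item $\big|\int\mu_kD^rw-(J_1+\dots+J_k)\big|\le\delta$,
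\item $\big|\int(\mu_k-\mu_{k-1})\,\partial_X\phi\big|
 \le\delta\|D\phi\|_{L^\infty}$
 for $k\ge1$, for each unit vector $X\in\xi_k^\perp$,
 and for each Lipschitz function $\phi$ on $B_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We take smooth $1$-periodic functions $\theta,\chi,\psi$ on $\R$
such that
$$
 |\theta^{(r)}|\le1,\qquad 0\le\chi\le1,\qquad
 \psi\ge0,\qquad\int_0^1\psi=1,
$$
$\theta^{(r)}=1$ on the support of $\chi$,
and $\chi=1$ on the support of $\psi$.
We also take $\chi_0\in C_c^\infty(B_3,[0,1])$ equal to $1$ on $B_2$.
Let $\mu_0$ be the translate by $x_*$ of a fixed smooth non-negative
function of integral $1$ supported in $B_\delta$.
For $\lambda_1,\dots,\lambda_q\ge1$, we set
$y_k:=\lambda_k\inner{\xi_k}{x}$ and
$$
 \chi_k:=\chi_{k-1}\,\chi(y_k),\qquad
 \mu_k:=\mu_{k-1}\,\psi(y_k),\qquad
 w:=\sum_{k=1}^q\lambda_k^{-r}\chi_{k-1}\,\theta(y_k)\,a_k .
$$
We call a quantity {\it negligible\/} if it is bounded by
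$\sum_kC_k/\lambda_k$, where $C_k$ may depend on $\delta$, the edges and
$\lambda_1,\dots,\lambda_{k-1}$, but not on $x_*$.
Choosing $\lambda_1,\lambda_2,\dots$ successively,
we can make finitely many negligible quantities as small as we wish.

By the Leibniz rule, $\|w\|_{r-1}$ is negligible, and
up to a uniformly negligible error, $D^rw$ equals
\begin{equation}\label{eq:Drw}
 \sum_{k=1}^q\chi_{k-1}\,\theta^{(r)}(y_k)\,J_k .
\end{equation}
At a given point, let $k_0\ge1$ be the first index with $\chi_{k_0}=0$,
or $k_0=q$ if there is none.
The terms with $k>k_0$ vanish, and the term with $k=k_0$
has norm at most $2\Lambda$.
For $k<k_0$, we have $\theta^{(r)}(y_k)=1$.
Since $1\ge\chi_0\ge\chi_1\ge\dots\ge0$, summation by parts
bounds the sum of these terms by $\Lambda$.
This proves the bounds for $w$.

The functions $\psi-1$ and $\theta^{(r)}$ have bounded primitives.
Integrating by parts in the direction $\xi_i$, we see that
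$$
 \int(\mu_i-\mu_{i-1})=\int\mu_{i-1}(\psi(y_i)-1),\qquad
 \int\mu_k\,\chi_{i-1}\,\theta^{(r)}(y_i)\quad(k<i)
$$
are negligible.
The first integral gives (1).
For $i\le k$, we have $\chi_{i-1}\theta^{(r)}(y_i)=1$
on the support of $\mu_k$.
Hence (1), \eqref{eq:Drw} and the second integral give (2).
For (3), we may assume $\phi(x_*)=0$ and $\|D\phi\|_{L^\infty}=1$.
Since $\partial_Xy_k=0$,
$$
 \int(\mu_k-\mu_{k-1})\,\partial_X\phi
 =-\int\phi\,(\partial_X\mu_{k-1})\,(\psi(y_k)-1).
$$
One more integration by parts, in the direction $\xi_k$,
shows that this is negligible, uniformly in $\phi$ and $X$.
\end{proof}

\subsection{Edges of the solutions}
For $\nu\ge2$, let $w_\nu$ be the map given by Lemma \ref{lem:laminate}
for $\delta=1/\nu$.

\begin{proposition}\label{prop:transfer}
Let $u\in C^r(\overline B_2,\R^p)$ and $x_\nu\in\overline B_1$, and let
$f_\nu\in C^{r-1,1}(\overline B_2,\R^N)$ satisfy $\|f_\nu\|_r\le m$.
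Suppose that the maps $F_\nu:=(u+w_\nu,f_\nu)$ solve
the same second order system on $B_2$.
Then a subsequence of the $2$-jets of $F_\nu$ at $x_\nu$ converges
to a jet $P$, and there exist $b_1,\dots,b_q\in\R^N$ such that
\begin{enumerate}
\item each edge $(\xi_k,(a_k,b_k))$ is compatible with $P$,
\item $\big|\sum_{k=k_1}^{k_2}\xi_k^{\otimes r}\otimes b_k\big|\le2m$
 whenever $1\le k_1\le k_2\le q$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mu_k^\nu$ be the functions in Lemma \ref{lem:laminate}
for $x_*=x_\nu$.
The norms $\|F_\nu\|_r$ are bounded.
Passing to a subsequence, we may assume that $x_\nu\to x_\infty$,
that the $(r-1)$-jets of $F_\nu$ at $x_\nu$ converge,
and that the symmetric tensors
$$
 Z_k=(Z_k',Z_k''):=\lim_{\nu\to\infty}\int\mu_k^\nu\,D^rF_\nu
 \qquad(k=0,\dots,q)
$$
exist.
By (1) and (2) of the lemma,
$Z_k'=D^ru(x_\infty)+J_1+\dots+J_k$ and $|Z_k''|\le m$.
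Applying (3) of the lemma to the derivatives of $F_\nu$ of order $r-1$,
we see that $Z_k-Z_{k-1}$ vanishes when one of its arguments lies in
$\xi_k^\perp$.
Therefore
$$
 Z_k-Z_{k-1}=\xi_k^{\otimes r}\otimes(a_k,b_k)
$$
for some $b_k$, and the second assertion follows by telescoping.

Take a constant vector $Y$ with $\inner{\xi_k}{Y}=1$.
Applying $\partial_Y^{r-2}$ to the system, we obtain
\begin{equation}\label{eq:diff}
 \cE'(j^2F_\nu)\big(D^2\partial_Y^{r-2}F_\nu\big)
 =\mathcal R(j^{r-1}F_\nu)
\end{equation}
almost everywhere, where $j^lF=(F,DF,\dots,D^lF)$
and $\mathcal R$ is a polynomial.
Since $r\ge3$, both $j^2F_\nu$ and $j^{r-1}F_\nu$ are uniformly
Lipschitz.
So they converge uniformly to constants on the $1/\nu$-balls
about $x_\nu$.
The function $\mu_k^\nu-\mu_{k-1}^\nu$ is bounded in $L^1$,
and its integral tends to $0$.
Integrating \eqref{eq:diff} against it, we obtain in the limit
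$\cE'(P)(\xi_k^{\otimes2}\otimes(a_k,b_k))=0$.
\end{proof}

\section{Intrinsicity of freeness}\label{sec:intrinsic}
Let $M$ be a closed $n$-manifold, and $\Met^r(M)$ the space of
$C^r$ Riemannian metrics on $M$ with the $C^r$ topology.
It is open in a Banach space, so its residual subsets are dense.

\subsection{Realizations of generic metrics}

\begin{theorem}\label{thm:free}
There exists a residual set of metrics $g\in\Met^r(M)$ such that
every isometric immersion of class $C^{r-1,1}$,
from any open subset of $(M,g)$ into any Euclidean space,
is free at every point.
\end{theorem}

\begin{proof}
We take countably many smooth charts $\overline B_3\to M$ such that,
for each open set $U$ and each $x\in U$, one of them satisfies
$x\in B_1$ and $\overline B_2\subset U$.
Fix one of these charts and positive integers $N$, $m$.
Let $\mathcal B$ be the set of $g\in\Met^r(M)$ admitting an isometric map
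$f\in C^{r-1,1}(\overline B_2,\R^N)$ with $\|f\|_r\le m$
which is not free at some point of $\overline B_1$.
By the Arzel\`a--Ascoli theorem, $\mathcal B$ is closed.
It suffices to show that it has no interior point.

Suppose that $g$ is an interior point.
Take an orthonormal basis $A_1,\dots,A_{s_n}$ of $\Sym$,
a number $t>0$, and a positive integer $L$.
We form a sequence of edges consisting of $s_n$ consecutive blocks,
the $i$-th of which is the cycle
$$
 (\omega_0,\,tc_0A_i),\ \dots,\ (\omega_{r+1},\,tc_{r+1}A_i)
$$
repeated $L$ times.
By \eqref{eq:cycle}, this sequence satisfies
$\Lambda\le t\sum_j|c_j||\omega_j|^r$.
We regard the corresponding $\Sym$-valued maps $w_\nu$
as tensor fields on $M$.
By Lemma \ref{lem:laminate}, we can fix $t$, {\it independently of $L$},
so that $g+w_\nu\in\mathcal B$ for all large $\nu$.

Let $f_\nu$ be a realization of $g+w_\nu$ as in the definition of
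$\mathcal B$, and $x_\nu\in\overline B_1$ a point where it is not free.
We apply Proposition \ref{prop:transfer} to the system
\eqref{eq:chr}, \eqref{eq:gauss}.
The $f$-part of the limit $P$ is the jet of an immersion,
since $g$ is positive definite, and it is not free.
Hence its map $\Pi$ is not surjective, and $\|\Pi\|\le2m$.
Let $S\in\Sym$ be a unit vector orthogonal to the image of $\Pi$,
and choose $i$ with $|\inner{A_i}{S}|\ge s_n^{-1/2}$.

Let $\beta_j$ be the sum of the $L$ vectors $b_k$ of the $i$-th block
which belong to the direction $\omega_j$.
By Lemma \ref{lem:product}, $\beta_j$ is normal and
$c_jLtA_i+\Pi(\beta_j)=0$ on $\omega_j^\perp$.
By Proposition \ref{prop:transfer} (2),
$|\sum_j\omega_j^{\otimes r}\otimes\beta_j|\le2m$.
Lemma \ref{lem:cycle} now yields
$$
 Lt\,s_n^{-1/2}\le|\inner{LtA_i+\Pi(\beta_0)}{S}|\le4C_0m^2 .
$$
This is false for large $L$.
\end{proof}

\subsection{Lower bounds for the dimension}

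\begin{corollary}\label{cor:lower}
For a residual set of $g\in\Met^r(M)$, no non-empty open subset of $M$
has a $C^{r-1,1}$ isometric immersion into $\R^N$ with $N<s_n+n$.
In particular, $N_r^{\loc}(n)\ge s_n+n$ and $N_r(n)\ge s_n+n$.
\end{corollary}

\begin{proof}
A free map has $s_n+n$ linearly independent partial derivatives.
\end{proof}

Since Theorem \ref{thm:free} gives freeness at {\it every\/} point,
topological obstructions to free maps also apply.
When $a$ is a power of $2$, the following example is attributed to
Eliashberg (cf.\ \cite{GR}).

\begin{lemma}\label{lem:sw}
Let $a\ge2$ be even, and $n=2a$.
If $M=\R P^a\times\R P^a$ has a free $C^2$ map into $\R^N$,
then $N\ge s_n+2n$.
\end{lemma}

\begin{proof}
The differential and the second fundamental form embed
$TM\oplus S^2TM$ into the trivial bundle of rank $N$.
Its complement $\mathcal N$ has rank $N-n-s_n$,
so it suffices to show that the Stiefel--Whitney class
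$w_n(\mathcal N)$ is non-zero.

Let $\tau_i$ and $\gamma_i$ be the tangent bundle and the
tautological line bundle of the $i$-th factor,
and set $x:=w_1(\gamma_1)$, $y:=w_1(\gamma_2)$.
Since $\tau_i\oplus\R\cong(a+1)\gamma_i$, the bundle
$S^2(\tau_i\oplus\R)=S^2\tau_i\oplus\tau_i\oplus\R$ is trivial.
Hence $w(\mathcal N)=w(\tau_1\otimes\tau_2)^{-1}$.
From $(\tau_1\oplus\R)\otimes(\tau_2\oplus\R)\cong
(a+1)^2\,\gamma_1\otimes\gamma_2$, we obtain
$$
 w(\mathcal N)=(1+x)^{a+1}(1+y)^{a+1}(1+x+y)^{-(a+1)^2}.
$$
Writing $(1+z)^{a+1}=\sum u_iz^i$ and $(1+z)^{-(a+1)^2}=\sum t_kz^k$,
we find that the coefficient of $x^ay^a$ is
$$
 \sum_{i,j=0}^au_{a-i}\,u_{a-j}\,t_{i+j}\binom{i+j}{i}\pmod 2 .
$$
The terms with $i\ne j$ cancel in pairs,
and $\binom{2i}{i}$ is even for $i\ge1$.
What remains is $u_a^2=(a+1)^2$, which is odd.
\end{proof}

Theorem \ref{thm:free} and Lemma \ref{lem:sw} give the following.

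\begin{corollary}\label{cor:lower2}
Let $n$ be divisible by $4$.
A generic $C^r$ metric on $\R P^{n/2}\times\R P^{n/2}$ has no
$C^{r-1,1}$ isometric immersion into $\R^N$ with $N<s_n+2n$.
In particular, $N_r(n)\ge s_n+2n$.
\end{corollary}

\section{Isometric realizations of $C^r$ metrics}\label{sec:realization}
We now prove the upper bounds.
Schauder estimates fail in $C^r$, so we combine
G\"unther's perturbation scheme \cite{G1} with paraproducts,
as used for this equation by H\"ormander \cite{Hormander}.

\subsection{Perturbation of free maps}
For a $1$-form $\alpha$ and a map $V$ into $\R^N$, we set
$$
 (\cS\alpha)_{ij}:=\partial_i\alpha_j+\partial_j\alpha_i,\qquad
 (\cL_fV)_{ij}:=\inner{f_i}{V_j}+\inner{f_j}{V_i}.
$$
If $f$ is free and $S$ is a symmetric tensor field,
let $E_f(\alpha,S)$ be the unique vector $V$ in the span of
the $f_i$ and $f_{ij}$ such that
$\inner{V}{f_i}=\alpha_i$ and $-2\inner{V}{f_{ij}}=S_{ij}$.
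The map $E_f$ is pointwise linear,
and $E_f(0,S)$ does not depend on the coordinates.
We have
\begin{equation}\label{eq:linear}
 I(f+V)=I(f)+\cL_fV+I(V),\qquad \cL_fE_f(\alpha,S)=\cS\alpha+S.
\end{equation}
We regard $\overline B_4$ as a subset of the torus
$\T:=\R^n/(10\Z)^n$, and fix $\rho\in C_c^\infty(B_4)$
equal to $1$ on $B_{7/2}$.
The next lemma is proved in Appendix \ref{sec:app}.

\begin{lemma}\label{lem:split}
For $\zeta\in C^{r+2}(\T)$ and $v\in C^r(\T,\R^N)$, there exist
a $1$-form $Z_\zeta(v)$ and a symmetric tensor field $W_\zeta(v)$
such that
$$
 I(\zeta v)=\cS\big(\zeta Z_\zeta(v)\big)+\zeta W_\zeta(v).
$$
They are the values at $(\zeta,v,v)$ of bounded trilinear maps
$C^{r+2}\times C^r\times C^r\to C^r$ commuting with translations.
\end{lemma}

\begin{proposition}\label{prop:perturb}
Let $f_0\in C^\infty(\overline B_4,\R^N)$ be free.
For $(f,h)$ near $(f_0,0)$ in $C^{r+2}\times C^r$,
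where $h$ is a symmetric tensor field supported in $\overline B_3$,
there exists a $C^r$ map $V(f,h)$ supported in $B_{7/2}$ such that
$$
 I(f+V(f,h))=I(f)+h,\qquad V(f,0)=0.
$$
If $f$ and $h$ are smooth, then $V(f,h)$ is smooth and depends
continuously on $(f,h)$ in the $C^\infty$ topology.
\end{proposition}

\begin{proof}
Take $\zeta\in C_c^\infty(B_{7/2})$ equal to $1$ on $\overline B_3$,
and consider the equation
$$
 v=\rho E_f\big(-Z_\zeta(v),\,h-W_\zeta(v)\big)
$$
in $C^r(\T,\R^N)$.
Its right-hand side is a bounded polynomial in $v$ and in
$c:=(\zeta,\rho E_f,h)\in C^{r+2}\times C^r\times C^r$,
and it is homogeneous quadratic in $v$ when $h=0$.
The implicit function theorem gives a unique small solution
$v=\mathcal V(c)$, with $\mathcal V$ smooth, and $v=0$ if $h=0$.
The map $V:=\zeta v$ equals
$E_f(-\zeta Z_\zeta(v),\,h-\zeta W_\zeta(v))$.
By \eqref{eq:linear} and Lemma \ref{lem:split}, $I(f+V)=I(f)+h$.

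By uniqueness, $v(\cdot+y)=\mathcal V(c(\cdot+y))$ for small $y\in\R^n$.
If $c$ is smooth, the right-hand side is a smooth function of $y$
with values in $C^r$.
Hence $v$ is smooth.
The chain rule at $y=0$ expresses each derivative of $v$
as a continuous function of finitely many derivatives of $c$,
which proves the last assertion.
\end{proof}

\subsection{Local realizations}

\begin{theorem}\label{thm:local}
For all $n\ge2$ and $r\ge3$, we have $N_r^{\loc}(n)=n(n+3)/2$.
\end{theorem}

\begin{proof}
By Corollary \ref{cor:lower}, it remains to realize
a germ $g$ of a $C^r$ metric at $0\in\R^n$ in $\R^{n+s_n}$.
We may assume $g_{ij}(0)=\delta_{ij}$.
Let $g_0$ be the Taylor polynomial of $g$ of degree $r$,
and $R_{ijkl}$ its curvature tensor at $0$,
with the sign for which $R_{1212}$ is a sectional curvature.
For large $t$, the array
$$
 G_{ik,jl}:=\tfrac13(R_{ijkl}+R_{kjil})
 +t(\delta_{ik}\delta_{jl}+\delta_{ij}\delta_{kl}+\delta_{il}\delta_{jk})
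$$
is a positive definite symmetric form on symmetric tensors.
So $G_{ik,jl}=\inner{e_{ik}}{e_{jl}}$
for a basis $\{e_{ik}=e_{ki}\}$ of $\R^{s_n}$.
The Bianchi identity gives $G_{ik,jl}-G_{il,jk}=R_{ijkl}$.
By the Gauss equation, the metric of the free germ
$(x,\frac12\sum e_{ik}x_ix_k)$ has curvature tensor $R_{ijkl}$ at $0$.
Identifying its normal coordinates with those of $g_0$,
we obtain a smooth free germ $f$ with $g_0-I(f)=O(|x|^3)$.

If $h:=g_0-I(f)=O(|x|^k)$ with $k\ge3$, then $f+E_f(0,h)$ has the same
$2$-jet as $f$, and its error is $O(|x|^{2k-2})$ by \eqref{eq:linear}.
After finitely many such steps, the $r$-jet of $g-I(f)$ vanishes at $0$.
Rescaling the coordinates, we may assume that $f$ is free on
$\overline B_4$.
Then $\rho(x/\ep)(g-I(f))$ tends to $0$ in $C^r$ as $\ep\to0$.
Proposition \ref{prop:perturb} gives a $C^r$ map inducing $g$ near $0$,
and this map is an embedding near $0$.
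\end{proof}

\subsection{Realizations of closed manifolds}
We use the basic step in the proof of G\"unther's embedding theorem.

\begin{fact}[{\cite{G2,G3}; see also \cite[Section 1.3]{HH}}]
\label{fact:G}
Let $B\subset\R^n$ be an open ball and $N\ge s_n+n+5$.
Let $f\in C^\infty(\overline B,\R^N)$ be free, and $a\in C_c^\infty(B)$.
Then there exists $U\in C_c^\infty(B,\R^N)$ such that
$f+U$ is free and $I(f+U)=I(f)+a^4dx_1^2$.
\end{fact}

After a rotation, $x_1$ may be replaced by any linear function $\ell$
of norm one.
We need a uniform version.

\begin{lemma}\label{lem:uniform}
Let $N\ge s_n+n+5$, and fix $\ell$.
Let $\cK$ be a $C^\infty$-compact set of pairs $(f,a)$,
where $f\in C^\infty(\overline B_4,\R^N)$ is free
and $a$ is a smooth function supported in $\overline B_2$.
Then there exists a compact set
$\cK'\subset C^\infty(\overline B_4,\R^N)$ of free maps such that,
for each $(f,a)\in\cK$, some $\tilde f\in\cK'$ satisfies
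$I(\tilde f)=I(f)+a^4d\ell^2$ and agrees with $f$ outside $B_{7/2}$.
\end{lemma}

\begin{proof}
Given $(f_0,a_0)\in\cK$, take $U$ as in Fact \ref{fact:G} for $B=B_3$.
The tensor field $h:=I(f)+a^4d\ell^2-I(f+U)$ is supported in $B_3$,
and tends to $0$ as $(f,a)\to(f_0,a_0)$.
By Proposition \ref{prop:perturb}, the map
$\tilde f:=f+U+V(f+U,h)$ is a free solution
depending continuously on $(f,a)$
in a compact neighborhood of $(f_0,a_0)$ in $\cK$.
Finitely many such neighborhoods cover $\cK$,
and we let $\cK'$ be the union of their images.
\end{proof}

It is not enough to realize smooth approximations of a $C^r$ metric
one at a time, since the size of the perturbations they allow
might shrink faster than the error.
We therefore magnify the manifold and keep all bounds uniform.
The treatment of the balls in finitely many classes is similar to
the one in \cite{Donaldson}.

\begin{theorem}\label{thm:global}
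Let $N\ge\max\{s_n+2n,\,s_n+n+5\}$.
Then each $C^r$ metric $g$ on a closed $n$-manifold $M$
is induced by a $C^r$ embedding into $\R^N$.
\end{theorem}

\begin{proof}
Fix a smooth metric $\bar g$.
For small $\ep>0$, we measure distances by $\ep^{-2}\bar g$,
choose a maximal set $\{p_\alpha\}$ with mutual distances at least $1$,
and take normal coordinates $B_5\to M$ at each $p_\alpha$.
The balls $B_1$ cover $M$, and all derivatives of the transition maps are
bounded independently of $\ep$.
The indices $\alpha$ can be divided into $j_0$ classes,
with $j_0$ independent of $\ep$, so that the balls $B_5$
in each class are disjoint.

We call a family of maps or tensor fields depending on $\ep$
{\it bounded\/} if its expressions in all these charts form a bounded,
hence precompact, subset of $C^\infty(\overline B_4)$.
A bounded family of maps is {\it uniformly free\/} on a set
if the Gram determinant of the $f_i$ and $f_{ij}$
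has a positive lower bound there, independent of $\ep$.
The norm $\|\cdot\|_r$ is the supremum of the norms on
$\overline B_4$ over all charts.
We take bounded functions $\varphi_\alpha$, supported in the balls $B_2$,
with $\sum\varphi_\alpha^4=1$.

In the chart $\alpha$, the metric $\ep^{-2}g$ differs by $O(\ep)$ in
$C^r$ from its value $g_\alpha$ at the center,
regarded as a metric with constant coefficients.
Hence $\hat g:=\sum\varphi_\alpha^4g_\alpha$ is a bounded family of
smooth, uniformly positive metrics, and
\begin{equation}\label{eq:error}
 h:=\ep^{-2}g-\hat g\quad\text{satisfies}\quad\|h\|_r=O(\ep).
\end{equation}
It suffices to realize $\ep^{-2}g$ for one $\ep$.

{\it Step 1: A uniformly free family.}
Starting from $f=0$, suppose that $f$ is bounded,
and uniformly free on the balls $\overline B_1$ of the first
$j-1$ classes.
This freeness survives perturbations which have norm less than
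some $\delta>0$ in $C^2$ in the charts of class $j$.
The non-free $2$-jets have codimension $N-n-s_n+1>n$.
By Thom's transversality theorem, any map in
$C^\infty(\overline B_4,\R^N)$ becomes free on $\overline B_1$
after adding a suitable $U\in C_c^\infty(B_2,\R^N)$ with
$\|U\|_2<\delta$.
The same $U$ works for nearby maps,
with a common lower bound for the Gram determinant.
By compactness, finitely many such $U$ suffice for all expressions of $f$.
Adding them in the charts of class $j$ completes the induction step.
After $j_0$ steps, $f$ is bounded and uniformly free on $M$.
Multiplying it by a small constant, we may assume that
$\hat g-I(f)$ is uniformly positive.

{\it Step 2: Realization of $\hat g$.}
In the charts, the values of $\hat g-I(f)$ lie in a fixed compact set of
positive definite forms.
Each positive definite form is a combination, with positive coefficients,
of a basis of $\Sym$ consisting of squares,
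and the coefficients remain positive for nearby forms.
Using a partition of unity by fourth powers, we obtain
linear functions $\ell_1,\dots,\ell_{i_0}$ of norm one
and smooth functions $\sigma_i$ such that
$S=\sum_i\sigma_i(S)^4d\ell_i^2$ near this compact set.
Thus
$$
 \hat g-I(f)=\sum_{\alpha}\sum_{i=1}^{i_0}a_{\alpha i}^4\,d\ell_i^2,
 \qquad a_{\alpha i}:=\varphi_\alpha\,\sigma_i(\hat g-I(f)),
$$
where each term is read in the chart $\alpha$,
and the $a_{\alpha i}$ are bounded.
For one $i$ and one class, we add all corresponding terms at once
by Lemma \ref{lem:uniform}, taking for $\cK$ the closure of the set of
the pairs $(f,a_{\alpha i})$ for all $\ep$ and all $\alpha$ in the class.
The new family is again bounded and uniformly free.
After $i_0j_0$ such operations, in which the $a_{\alpha i}$ are kept
fixed, we obtain a bounded, uniformly free family $\hat f$
with $I(\hat f)=\hat g$.

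{\it Step 3: Removal of the error.}
Write $\cL:=\cL_{\hat f}$, $E:=E_{\hat f}$ and
$\zeta_\alpha:=\varphi_\alpha^2$.
Since $\sum\zeta_\alpha^2=1$, we have
$\sum I(\zeta_\alpha V)=I(V)+|V|^2\sum d\zeta_\alpha^2$.
For $V\in C^r(M,\R^N)$, we set
$$
 \cQ(V):=\sum_\alpha\zeta_\alpha\,
 E\big(Z_{\zeta_\alpha}(\rho V),W_{\zeta_\alpha}(\rho V)\big)
 -|V|^2E\Big(0,\sum_\alpha d\zeta_\alpha^2\Big),
$$
where each term of the first sum is computed in its own chart.
By Lemma \ref{lem:split} and \eqref{eq:linear}, $\cL\cQ(V)=I(V)$.
Hence $\cG(V):=V+\cQ(V)$ satisfies
$$
 I(\hat f+V)=\hat g+\cL\cG(V).
$$
The bilinear map defining $\cQ$ is bounded on $C^r$ uniformly in $\ep$.
So $\cG$ has a smooth inverse on a ball about $0$ whose radius is
independent of $\ep$.
Let $\mathcal Y$ be the space of smooth maps $Y$ with $\cL Y=0$.
By \eqref{eq:error}, for small $\ep$ and small $Y\in\mathcal Y$,
the $C^r$ map
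$$
 f_Y:=\hat f+\cG^{-1}\big(E(0,h)+Y\big)
$$
is defined, and $I(f_Y)=\hat g+h=\ep^{-2}g$.

{\it Step 4: Removal of double points.}
The maps $f_Y$ are uniformly bounded in $C^2$
and induce uniformly positive metrics.
Hence there is $d\in(0,1)$, independent of $\ep$, such that they separate
all pairs of distinct points at distance at most $d$.
Let $x,y$ be at distance at least $d$, and let $z\in\R^N$ be a unit vector.
Take a smooth map $Y_0$ equal to $z$ near $x$ and to $0$ near $y$,
with $\|Y_0\|_{r+1}$ bounded independently of $\ep,x,y,z$.
Then $Y:=Y_0-E(0,\cL Y_0)$ belongs to $\mathcal Y$,
is uniformly bounded in $C^r$, and satisfies $Y(x)-Y(y)=z$.
The derivative of $\cG^{-1}$ at $E(0,h)$ is $\mathrm{id}+O(\ep)$.
Therefore we can fix $\ep$ so that the derivative of
$Y\mapsto f_Y(x)-f_Y(y)$ at $0$ is surjective for all such pairs $(x,y)$.

These pairs form a compact set.
So there is a finite-dimensional subspace
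$\mathcal Y_0\subset\mathcal Y$ such that
$(Y,x,y)\mapsto f_Y(x)-f_Y(y)$ is a $C^1$ submersion
for small $Y\in\mathcal Y_0$ and for $x,y$ at distance greater than $d$.
Its zero set has dimension
$\dim\mathcal Y_0+2n-N<\dim\mathcal Y_0$,
and thus projects to a set of measure zero in $\mathcal Y_0$.
For small $Y$ outside this set, $f_Y$ is an embedding.
\end{proof}

Since $s_n+2n\ge s_n+n+5$ for $n\ge5$,
Corollary \ref{cor:lower2} and Theorem \ref{thm:global}
give the second formula of \eqref{eq:main}.

\begin{corollary}\label{cor:exact}
If $n\ge8$ is divisible by $4$ and $r\ge3$, then $N_r(n)=n(n+5)/2$.
\end{corollary}

\subsection{Summary of the dimensions}
Table \ref{table} collects the bounds proved above.
They remain true if embeddings are replaced by immersions.
The gaps in the last two rows are not closed in this paper.

\begin{table}[ht]
\centering
\begin{tabular}{l|cc}
\hline
 & lower bound & upper bound\\
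\hline
$N_r^{\loc}(n)$, $n\ge2$ & $s_n+n$ & $s_n+n$\\
$N_r(n)$, $n=8,12,16,\dots$ & $s_n+2n$ & $s_n+2n$\\
$N_r(4)$ & $18$ & $19$\\
$N_r(n)$, other $n\ge2$ & $s_n+n$ & $s_n+n+\max\{n,5\}$\\
\hline
\end{tabular}
\medskip
\caption{Least dimensions for $C^r$ isometric embeddings
of $C^r$ metrics, $3\le r<\infty$.}
\label{table}
\end{table}

\appendix
\section{Proof of Lemma \ref{lem:split}}\label{sec:app}
Let $\kappa$ be a real Schwartz function on $\R^n$ whose Fourier
transform equals $1$ near $0$.
For $j\ge0$, let $\Sigma_j$ be convolution with $2^{jn}\kappa(2^jx)$,
and set $\Sigma_{-1}:=0$, $\Delta_j:=\Sigma_j-\Sigma_{j-1}$.
All moments of $\kappa$ of positive order vanish.
So Taylor's formula gives, for integers $k,l\ge0$, the standard estimates
$$
 \|D^l\Delta_ju\|_0\le C2^{j(l-k)}\|u\|_k,\qquad
 \|D^l\Sigma_ju\|_0\le C2^{j\max\{l-k,0\}}\|u\|_k .
$$
We set
$$
 T(a,b):=\sum_{j\ge0}\inner{\Sigma_{j-1}a}{\Delta_jb},\qquad
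 R(a,b):=\sum_{j\ge0}\inner{\Delta_ja}{\Delta_jb}.
$$
Telescoping gives $\inner{a}{b}=T(a,b)+T(b,a)+R(a,b)$ for $a,b\in C^1$.
We claim that
\begin{equation}\label{eq:para}
 R:C^{r-1}\times C^{r-1}\to C^r,\qquad T:C^1\times C^r\to C^r
\end{equation}
are bounded.
The $j$-th term of $R$ has $C^r$ norm at most
$C2^{-j(r-2)}\|a\|_{r-1}\|b\|_{r-1}$, which is summable since $r\ge3$.
A derivative of order at most $r$ of the $j$-th term of $T$
is a sum of products of $D^k\Sigma_{j-1}a$ and $D^l\Delta_jb$
with $k+l\le r$.
Unless $(k,l)=(0,r)$, such a product is bounded by
$C2^{-j}\|a\|_1\|b\|_r$.
In the remaining case, let $c$ be a derivative of $b$ of order $r$.
Summation by parts gives
$$
 \sum_{j\le J}\inner{\Sigma_{j-1}a}{\Delta_jc}
 =\inner{\Sigma_Ja}{\Sigma_Jc}-\sum_{j\le J}\inner{\Delta_ja}{\Sigma_jc}.
$$
Since $c$ is continuous, the right-hand side converges uniformly,
and it is bounded by $C\|a\|_1\|c\|_0$.
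This proves \eqref{eq:para}.

For $v\in C^r(\T,\R^N)$, we have $v_{ij}\in C^1$.
Hence
$$
 Z_i:=T(v_i,v),\qquad W_{ij}:=R(v_i,v_j)-2T(v_{ij},v)
$$
are bounded quadratic maps of $v$ with values in $C^r$.
The identity $T(v_i,v_j)=\partial_jT(v_i,v)-T(v_{ij},v)$ shows that
$I(v)=\cS Z+W$.
Finally,
$$
 I(\zeta v)_{ij}=\zeta^2I(v)_{ij}
 +\tfrac12\zeta(\zeta_i\partial_j+\zeta_j\partial_i)|v|^2
 +\zeta_i\zeta_j|v|^2 .
$$
Expanding $\cS(\zeta Z_\zeta(v))$ by the Leibniz rule, we see that
$$
 Z_\zeta(v)_i:=\zeta Z_i+\tfrac12|v|^2\zeta_i,\qquad
 W_\zeta(v)_{ij}:=\zeta W_{ij}-2(\zeta_iZ_j+\zeta_jZ_i)-|v|^2\zeta_{ij}
$$
satisfy the required identity.
All the operations used commute with translations.
\qed

\end{document}
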